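\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\atoms}{\mathbb{A}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\aut}{\mathcal{A}}
\newcommand*{\hyp}{\mathcal{H}}
\newcommand*{\lang}{\mathcal{L}}
\newcommand*{\lb}[1]{\mathsf{#1}}
\newcommand*{\Pol}{\mathsf{Pol}}
\DeclareMathOperator{\supp}{\mathsf{supp}}
\DeclareMathOperator{\orb}{\mathsf{orb}}

\begin{document}

\title[Learning Nondeterministic Nominal Automata and DNF Formulas]{Optimal Lower Bounds for Learning Nondeterministic Nominal Automata and DNF Formulas}
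\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{nominal automata, residual automata, exact learning, query complexity, DNF, certificates}

\begin{abstract}
Can nondeterministic automata over an infinite alphabet be learned faster than by trying all of them?
Moerman and Sammartino left open whether these automata, or even the residual ones, can be learned efficiently.
We prove that exhaustive search is optimal up to a constant factor in the exponent.
An automaton with $n$ orbits and $k$ registers is specified by $O(\tau)$ bits, where $\tau=n^2\,2^{\Theta(k\log k)}$.
For $k\ge2$ and $n$ at least a constant multiple of $k$, every learner with membership and equivalence queries needs $2^{\Omega(\tau)}$ queries or a hypothesis automaton of size $2^{2^{\Omega(\tau)}}$.
Both bounds are attained, and they hold already for residual targets with short characterising words.
The same method settles a question asked by Hellerstein, Pillaipakkamnatt, Raghavan and Wilkins in 1996: DNF formulas do not have polynomial certificates.
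Learning $n^2$-term DNF formulas on $n$ variables with DNF hypotheses costs $2^{\Theta(\sqrt{n\log n})}$, with or without membership queries.
All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

In exact learning one identifies an unknown language by asking whether given words belong to it, and whether given hypotheses describe it.
Angluin's algorithm $\mathsf{L}^\star$ does this in polynomial time for deterministic finite automata~\cite{Ang87}.
It has been carried over to \emph{nominal automata}~\cite{BKL14}, a form of register automata~\cite{KF94} that reads data values and compares them for equality.
The deterministic ones can be learned~\cite{MSS17,Fuj26}, and over a fixed alphabet $n^{O(k)}$ queries suffice for $n$ orbits of states and $k$ registers~\cite{Zho24}.

Nondeterministic nominal automata cannot be determinised, and much less is known about them.
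Moerman and Sammartino~\cite{MS22} showed that the \emph{residual} ones have canonical forms and gave a learning algorithm for them.
Its number of queries is at least exponential in the length of the words that characterise the states.
They asked for an efficient algorithm in terms of that length, and asked whether all nondeterministic nominal automata can be learned efficiently.
For the whole class they could only offer enumeration, which submits the automata one after another.

There is a second generic strategy, namely to submit the majority vote of all remaining candidates~\cite{Ang88,Lit88}.
It needs few queries but enormous hypotheses.
We show that no learner substantially beats both strategies at once (Figure~\ref{fig:summary}).
This is specific to data.
Over a fixed finite alphabet there are $2^{\Theta(n^2)}$ nondeterministic automata with $n$ states, yet $\mathsf{L}^\star$ learns each of them in time polynomial in $2^n$ and the length of the counterexamples.

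\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{lccc}
 & queries & & hypothesis size\\ \hline
enumeration & $2^{O(\tau)}$ & and & $O(n+k)$\\
majority vote & $O(\tau)$ & and & $2^{2^{O(\tau)}}$\\
every learner & $2^{\Omega(\tau)}$ & or & $2^{2^{\Omega(\tau)}}$
\end{tabular}
\caption{Learning nondeterministic nominal automata with $n$ orbits and $k$ registers, for $k\geq2$ and $n\geq Ck$. Here $\tau=n^2\,2^{\Theta(k\log k)}$.}
\label{fig:summary}
\end{figure}

Our method also applies to the weakest form of nondeterminism, a single choice between conjunctions.
This is a formula in disjunctive normal form (DNF), and it occurs in register automata as a family of transitions with overlapping guards.
Hellerstein, Pillaipakkamnatt, Raghavan and Wilkins~\cite{HPRW96} asked whether DNF formulas have \emph{polynomial certificates}.
Equivalently, can they be learned with polynomially many membership and equivalence queries, using DNF hypotheses of polynomial size and unlimited computation?
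Without membership queries the answer is negative~\cite{Ang90} and the precise cost is known~\cite{HKSS12}.
With them, unconditional lower bounds were known only for hypotheses not much larger than the target~\cite{HR05}.
We answer the question negatively and determine the cost.

The paper makes the following contributions.
\begin{itemize}
\item Section~\ref{sec:consensus}: We reduce both problems to the construction of a \emph{consensus}. This is a language that has no small description, although on each word it agrees with almost all members of a family of small targets.
\item Section~\ref{sec:nominal}: We prove the lower bound of Figure~\ref{fig:summary} (Theorem~\ref{thm:nominal}). It holds for randomised learners and for residual targets with characterising words of polynomial length. Two registers therefore suffice for a negative answer to both questions of~\cite{MS22} (Corollary~\ref{cor:poly}). We also show that characterising words have no computable bound in general.
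\item Section~\ref{sec:dnf}: We prove that learning $n^2$-term DNF formulas needs $n^{\Omega(b)}$ queries or hypotheses with $2^{\Omega(n/b)}$ terms, for every $b$ between a constant and $n/4$ (Theorem~\ref{thm:dnf}). This matches the upper bound of~\cite{HKSS12}, which uses no membership queries. The bound transfers to register automata with conjunctive guards.
\end{itemize}

Apart from textbook facts, the lower bounds rely on a single published theorem, the existence of good low-density parity-check codes.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary logarithm.

\subsection{Nominal Sets}

We follow~\cite{Pit13,BKL14}.
Let $\atoms$ be a countably infinite set of \emph{atoms}, and consider a set $X$ on which the finite permutations of $\atoms$ act.
A set $A\subset\atoms$ \emph{supports} $x\in X$ if every permutation fixing $A$ pointwise fixes $x$.
We call $X$ \emph{nominal} if every element has a finite support; there is then a least one, $\supp(x)$.
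The \emph{dimension} of $X$ is the largest size of a least support.
A subset or function is \emph{equivariant} if the action preserves it.
The \emph{$A$-orbit} of $x$ consists of all $\pi x$ where $\pi$ fixes $A$ pointwise.
For $A=\emptyset$ this is the \emph{orbit} $\orb(x)$.
The set $\atoms^{(k)}$ of $k$-tuples of distinct atoms is a single orbit.

\begin{lemma}\label{lem:orbits}
Let $O$ be a single orbit of dimension at most $k$.
\begin{enumerate}
\item There is an equivariant surjection $\atoms^{(k)}\to O$.
\item For finite $A\subset\atoms$, the set $O$ has at most $(k+1)^{|A|}$ many $A$-orbits.
\end{enumerate}
\end{lemma}
\begin{proof}
Ad (1), choose $x\in O$ and a tuple $\bar a\in\atoms^{(k)}$ containing $\supp(x)$.
The map $\pi\bar a\mapsto\pi x$ is well defined, equivariant and onto.

Ad (2), the $A$-orbit of a tuple in $\atoms^{(k)}$ is determined by recording, for each atom of $A$, its position in the tuple or its absence.
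The map from (1) sends $A$-orbits onto $A$-orbits.
\end{proof}

\subsection{Nominal Automata}

Until Section~\ref{sec:dnf} alphabets have the form $\Sigma=\Gamma\times\atoms$, for a finite set $\Gamma$ of \emph{labels}.
We write a letter as $\gamma(a)$, or as $\gamma$ when its atom plays no role.

\begin{definition}
An \emph{automaton} $\aut$ has a nominal set $Q$ of states with finitely many orbits, equivariant sets $I,F\subseteq Q$ of initial and final states, and an equivariant transition relation $\delta\subseteq Q\times\Sigma\times Q$.
It is an \emph{$(n,k)$-automaton} if $Q$ has at most $n$ orbits and dimension at most $k$.
Its \emph{size} $|\aut|$ is the least $S\geq 2$ for which it is an $(S,S)$-automaton.
\end{definition}

The dimension plays the role of the number of registers.
The size does not count transitions, which only strengthens our lower bounds.
The language $\lang(\aut)$ is defined as usual.
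A word $u$ \emph{characterises} a state $q$ if the language accepted from $q$ is $\{w\mid uw\in\lang(\aut)\}$.
The automaton is \emph{residual} if all states have characterising words~\cite{DLT02,MS22}.
A word is an \emph{anchor} for $q$ if the set of states that it reaches from $I$ is exactly $\{q\}$.
An anchor for $q$ characterises $q$.

Let $\theta(k)$ be the number of orbits of $\atoms^{(k)}\times\atoms\times\atoms^{(k)}$.
These orbits are equality patterns, so
\[ \max(k!,\,2k+1)\le\theta(k)\le(2k+1)^{2k+1}. \]
Our main parameter is
\[ \tau \coloneqq n^2\,\theta(k), \]
the number of orbits of possible transitions with a given label on the state set $[n]\times\atoms^{(k)}$.

\subsection{Exact Learning}

A \emph{teacher} holds a target language $\lang$.
A \emph{membership query} asks whether $w\in\lang$.
An \emph{equivalence query} submits a hypothesis $\hyp$.
If $\lang(\hyp)=\lang$ the learner has succeeded.
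Otherwise the teacher \emph{refutes} $\hyp$ with a counterexample of its choice from the symmetric difference $\lang(\hyp)\mathbin{\triangle}\lang$.
Our \emph{learners} are arbitrary strategies.
They may be randomised, need not be computable, and may know the parameters of the target.
The same terms apply to Boolean functions, viewed as sets of assignments.

\begin{proposition}\label{prop:upper}
Fix $\Gamma$ and let $n,k\ge1$. The $(n,k)$-automata can be learned
\begin{enumerate}
\item with $2^{O(\tau)}$ equivalence queries whose hypotheses are $(n,k)$-automata;
\item with $O(\tau)$ equivalence queries whose hypotheses have size $2^{2^{O(\tau)}}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:orbits}, a non-empty state set of an $(n,k)$-automaton is an equivariant image of $[n]\times\atoms^{(k)}$.
Taking preimages of $I$, $F$ and $\delta$ preserves the language.
So there are at most $M=2^{|\Gamma|\tau+2n}$ candidates, and (1) follows by trying each.

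For (2), submit the set of words accepted by more than half of the candidates consistent with the answers so far.
Each counterexample removes at least half of them.
The hypothesis is a union of at most $2^M$ products of at most $M$ candidates.
Each product has dimension at most $kM$ and at most $n^M(kM)^{kM}$ orbits.
\end{proof}

\section{Consensus Languages}\label{sec:consensus}

Both lower bounds use an adversary argument that goes back to~\cite{Ang90,Heg95,HPRW96}.
We give it in a form that covers randomised learners and controls the counterexamples.

\begin{definition}
Let $(\lang_\kappa)$ be a finite family of subsets of a set $X$, with a probability distribution on the \emph{keys} $\kappa$.
A set $\lang_\infty\subseteq X$ is an \emph{$\varepsilon$-consensus} of the family if
\[ \Pr_\kappa\,[\,w\in\lang_\kappa\mathbin{\triangle}\lang_\infty\,]\le\varepsilon\qquad\text{for every }w\in X . \]
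\end{definition}

\begin{lemma}\label{lem:adversary}
Let $\lang_\infty$ be an $\varepsilon$-consensus of $(\lang_\kappa)$.
Consider a learner, and suppose that for each hypothesis $\hyp$ it may submit we are given some $w_\hyp\in\lang(\hyp)\mathbin{\triangle}\lang_\infty$.
For every $q$ there are a key $\kappa$ and a teacher for $\lang_\kappa$ such that, with probability at least $1-q\varepsilon$, each hypothesis $\hyp$ among the first $q$ queries is refuted with $w_\hyp$.
\end{lemma}
\begin{proof}
The teacher for $\lang_\kappa$ returns $w_\hyp$ whenever this is a counterexample, and otherwise gives any correct answer.

Fix the random choices of the learner.
Simulate its first $q$ queries, answering membership queries according to $\lang_\infty$ and refuting each $\hyp$ with $w_\hyp$.
The simulation involves at most $q$ elements of $X$ and does not depend on $\kappa$.
With probability at least $1-q\varepsilon$ over $\kappa$, the sets $\lang_\kappa$ and $\lang_\infty$ agree on all these elements.
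In that case the real interaction coincides with the simulation.
Averaging over the choices of the learner, we find one key for which they coincide with probability at least $1-q\varepsilon$.
\end{proof}

The difficulty is that the agreement must hold on \emph{every} word.
A family of targets usually has words that nearly all accept, words that nearly all reject, and words in between.
A membership query of the third kind is informative.
We remove such words by declaring them \emph{invalid} and letting all targets accept them, which takes a single nondeterministic guess of a local defect.
An error-correcting code then leaves only two kinds of valid words.
A random key tells the two kinds apart on any given word, but no small hypothesis does so on all words.

\section{Learning Nondeterministic Nominal Automata}\label{sec:nominal}

A valid word will list the graphs of two polynomials $f$ and $g$ alternately, many times over.
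The consensus accepts it if $f=g$.
A target compares $f$ and $g$ at one secret point per repetition, and keeps these points in its transition relation.
We first develop the tools for checking validity and for storing the key.
Then we construct the consensus, make the targets residual, and prove the main result (Theorem~\ref{thm:nominal}).

\subsection{Tableaux}

For a word $w$ and distinct atoms $a,b$, let $w[a,b]$ be obtained by replacing the atom $a$ with $1$, the atom $b$ with $2$, and every other atom with $0$.
This is a word over a finite alphabet.

\begin{definition}
A property of words is \emph{$s$-checkable} if some nondeterministic finite automaton with at most $s$ states has the following behaviour: $w$ violates the property if and only if $w[a,b]$ is accepted for some distinct $a,b$.
\end{definition}

The words violating an $s$-checkable property are accepted by an $(s,2)$-automaton, which guesses $(a,b)$ initially and simulates the finite automaton.
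The conjunction of an $s$-checkable and an $s'$-checkable property is $(s+s')$-checkable.
For a fixed regular language $K$, the property ``$w[a,b]\in K$ for all distinct $a,b$'' is $O(1)$-checkable.

Let $M$ be a nondeterministic Turing machine with one tape, with cells $1,2,\dots$, started in cell $1$ on the blank tape.
Some of its instructions carry an \emph{output symbol}.
Executing such an instruction with symbol $\gamma$ in cell $i$ \emph{emits} the pair $(\gamma,i)$.

Take an accepting computation that stays within the first $W\geq2$ cells, and distinct atoms $a_1,\dots,a_W$.
Write each configuration as a row of $W$ letters.
The $i$-th letter has atom $a_i$, and its label gives the symbol in cell $i$.
For the scanned cell the label also gives the control state and, except in the last row, the instruction executed next.
Put a separator between consecutive rows and a letter with label $\#$ after the last row; these letters have arbitrary atoms.
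We call the resulting word a \emph{tableau} of $M$.

A letter is \emph{visible} if its label contains an instruction with an output symbol $\gamma$, and we then abbreviate the letter to $\gamma(a)$.
The visible letters of a tableau form its \emph{visible word}.
This is the sequence of emitted pairs, with $(\gamma,i)$ read as $\gamma(a_i)$.
The following lemma is the usual device behind the undecidability of universality for register automata (cf.~\cite{NSV04}).

\begin{lemma}\label{lem:tableau}
For fixed $M$, being a tableau and being a non-empty concatenation of tableaux are $O(1)$-checkable properties.
The finite automata are computable from $M$.
\end{lemma}
\begin{proof}
Require that the word is a non-empty sequence of blocks ending in $\#$ (a single block, for the first property), and that each block satisfies the following.
\begin{enumerate}
\item The block consists of separated rows of length at least two. Each row has exactly one scanned cell. Its instruction is applicable and keeps the head inside the row. The first row is initial and the last one is accepting.
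\item No atom occurs twice in a row. If $a$ is directly followed by $b$ in one row of the block, then this is so in all its rows.
\item Suppose $a$ occurs in two consecutive rows. Then its tape symbol in the second row, and the presence and state of the head there, are those dictated by the labels at $a$ and at its neighbours in the first row.
\end{enumerate}
Each condition says that all words $w[a,b]$ lie in a fixed regular language.
A repetition-free sequence of length at least two is determined by its set of adjacent pairs.
So (2) says that all rows of a block carry the same sequence of distinct atoms.
Given this, (1) and (3) say that the rows form an accepting computation.
\end{proof}

Different tableaux in a concatenation need not have any atoms in common.
This will matter in Lemma~\ref{lem:splice}.

\subsection{Keys and Tests}

Fix $N\geq1$ and $k\geq2$, and put $D\coloneqq N^2\theta(k)$.
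An \emph{address} is a triple $(i,j,o)$, where $i,j\in[N]$ and $o$ is an orbit of $\atoms^{(k)}\times\atoms\times\atoms^{(k)}$.
Represent $o$ by the least tuple in $[2k+1]^{2k+1}$ with its equality pattern, and number the addresses $1,\dots,D$ lexicographically.
As $(2k+1)^{2k+1}\le(k!)^{O(1)}$, this list can be computed in time $D^{O(1)}$.
A \emph{key} is a string $\kappa\in\{0,1\}^D$, and keys are distributed uniformly.

Let $(i,j,o)$ be the $r$-th address and let $\beta\in\{0,1\}$.
We write $\lb{test}(r,\beta)$ for any word
\[ \lb{ld}(x_1)\cdots\lb{ld}(x_k)\;\lb{up}^i\;\lb{bit}_\beta(y)\;\lb{dn}^j\;\lb{ck}(z_1)\cdots\lb{ck}(z_k)
\qquad\text{with }(\bar x,y,\bar z)\in o . \]

\begin{lemma}\label{lem:test}
For each key $\kappa$ there is a $(2N+2k+1,k)$-automaton $\mathcal{T}_\kappa$ with a \emph{home} state of empty support, such that the following holds.
There is a run from the home state on $\lb{test}(r,\beta)$ if and only if $\kappa_r=\beta$, and every such run ends in the home state.
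\end{lemma}
\begin{proof}
There are states $U(i,\bar x)$ and $V(i,\bar x)$ for $i\in[N]$ and $\bar x\in\atoms^{(k)}$.
There are also states $U(0,\bar x)$ and $V(0,\bar x)$ for all tuples $\bar x$ of at most $k$ distinct atoms.
The two states with the empty tuple are identified and form the home state.

In a state $U(0,\bar x)$, the letter $\lb{ld}(a)$ appends $a$ to the tuple.
The letter $\lb{up}$ increments the counter of a $U$-state, and $\lb{dn}$ decrements that of a $V$-state.
In a state $V(0,\bar z)$, the letter $\lb{ck}(a)$ removes the first entry of the tuple, provided that this entry is $a$.
These transitions exist whenever the result is a state.
Finally, there is a transition
\[ U(i,\bar x)\xrightarrow{\ \lb{bit}_\beta(y)\ }V(j,\bar z)\qquad(i,j\in[N]) \]
exactly if $\kappa$ has the bit $\beta$ at the address $(i,j,\orb(\bar x,y,\bar z))$.

On a test word the automaton reaches $U(i,\bar x)$ and then moves to some $V(j',\bar z')$.
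It can read the rest of the word exactly if $j'=j$ and $\bar z'=\bar z$, and it then returns home.
\end{proof}

\subsection{Segments and Valid Words}

A \emph{level} is an integer $\ell$ with $4\le\ell\le D/12$ and $D\le2^\ell$.
Given a level, we put
\[ R\coloneqq\lfloor D/(12\ell)\rfloor,\qquad d\coloneqq2^{8\ell}. \]
Then $R\ell\ge D/24$, and both $2R+1$ and $2k+1$ are at most $D\le d$.

Let $\F$ be the field with $2^{4\ell}$ elements, represented by bit strings modulo the first irreducible polynomial of degree $4\ell$.
We identify $\F^2$ with $[d]$.
A point $p=(p_1,p_2,p_3)\in\F^3$ is a string of $12\ell$ bits, and $p[r]$ denotes its $r$-th bit.

Let $\Pol$ be the set of polynomials over $\F$ in three variables, of degree less than $2^{3\ell}$ in each variable.
There are $2^{9\ell}$ coefficients, so
\begin{equation}\label{eq:many}
|\Pol|>2^{2^{9\ell}} .
\end{equation}
A non-zero polynomial of total degree $h$ vanishes on at most a fraction $h/|\F|$ of all points~\cite{Sch80,Zip79}.
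For distinct $f,g\in\Pol$ and uniform $p\in\F^3$ this gives
\begin{equation}\label{eq:far}
\Pr_p\,[f(p)=g(p)]\le3\cdot2^{-\ell}\le2^{-\ell/2}.
\end{equation}

\begin{construction}\label{con:machine}
We fix one Turing machine $M$ for the rest of the proof.
It guesses $N\geq 1$ and $k\geq 2$, and then does one of two things.
We describe its output by the visible word, so $a_i$ is the atom of cell $i$.
Test words are emitted using the cells $1,\dots,2k+1$.

\emph{Passwords.} The machine guesses $\lambda\in\{0,1\}^D$, emits
\[ \lb{pwd}\;\lb{n}^N\,\lb{k}^k\;\lb{test}(1,\lambda_1)\cdots\lb{test}(D,\lambda_D), \]
and accepts.
A tableau of such a computation is a \emph{password spelling $\lambda$}.

\emph{Segments.} The machine guesses a level $\ell$, an index $e\in[2R]$ and some $f\in\Pol$.
It emits
\[ \lb{seg}\;\lb{n}^N\,\lb{k}^k\;\lb{pub}(a_1)\cdots\lb{pub}(a_d)\;\lb{cur}(a_e)\,\lb{nxt}(a_{e+1}), \]
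followed by $\lb{first}$ if $e=1$ and by $\lb{last}$ if $e=2R$.
Let $t=\lceil e/2\rceil$.
For each $p\in\F^3$ in turn, the machine then emits the \emph{entry}
\[ \lb{ent}\;\Bigl(\,\prod_{r=1}^{12\ell}\lb{test}\bigl(12\ell(t-1)+r,\;p[r]\bigr)\Bigr)\;
\lb{fst}\bigl(a_{(p_1,p_2)}\bigr)\,\lb{snd}\bigl(a_{(p_3,f(p))}\bigr), \]
and it accepts after the last entry.
A tableau of such a computation is a \emph{segment} with index $e$, polynomial $f$ and \emph{public atoms} $a_1,\dots,a_d$.

The machine has no other accepting computations.
\end{construction}

Since $N,k\le D\le2^\ell$, all objects involved in a segment have size $2^{O(\ell)}$ and can be computed in time $2^{O(\ell)}$.
A computation of $T$ steps has a tableau of length $O(T^2)$.
So for every choice of parameters and public atoms there is a segment of length $2^{O(\ell)}$.
Likewise, every $\lambda$ is spelled by a password of length $D^{O(1)}$.

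Let $\Sigma_0=\Gamma_0\times\atoms$ be the alphabet of the tableaux of $M$.
It does not depend on $N$ and $k$, and neither does any hidden constant below.
From now on, segments and passwords are those for our fixed $N$ and $k$.

\begin{definition}
A word is \emph{valid}, of \emph{type} $(f,g)$, if it has the form $\sigma_1\cdots\sigma_{2R}$, where
\begin{itemize}
\item the $\sigma_e$ are segments with a common level and a common list of public atoms;
\item $\sigma_e$ has index $e$;
\item $\sigma_e$ has polynomial $f$ for odd $e$, and $g$ for even $e$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:valid}
Being valid and being a password are $O(N+k)$-checkable properties.
A valid word determines its level and its type.
\end{lemma}
\begin{proof}
A password is a tableau whose visible word starts with $\lb{pwd}\,\lb{n}^N\lb{k}^k\,\lb{ld}$.
This is $O(N+k)$-checkable by Lemma~\ref{lem:tableau}.
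For validity consider the following conditions, in which factors are taken in visible words.
\begin{enumerate}
\item The word is a non-empty concatenation of tableaux, and the visible word of each starts with $\lb{seg}\,\lb{n}^N\lb{k}^k\,\lb{pub}$.
\item A factor $\lb{pub}(a)\,\lb{pub}(b)$ occurs in all of the tableaux or in none.
\item The first tableau contains $\lb{first}$ and the last one contains $\lb{last}$. If a tableau other than the last contains $\lb{nxt}(a)$, the next one contains $\lb{cur}(a)$.
\item A factor $\lb{fst}(a)\,\lb{snd}(b)$, where possibly $a=b$, occurs in all of the odd-numbered tableaux or in none. The same holds for the even-numbered ones.
\end{enumerate}
Condition (1) is $O(N+k)$-checkable and the others are $O(1)$-checkable.
Valid words satisfy all four.

Conversely, (1) gives a sequence of segments.
By (2) they have the same list of public atoms, and the length of this list determines the level.
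By (3) their indices are $1,\dots,2R$.
Given the public atoms, the factors in (4) determine the graph of the polynomial of a segment, and by~\eqref{eq:far} the graph determines the polynomial.
So the word is valid and has a unique type.
\end{proof}

\subsection{The Consensus}

We define
\[ \lang_\infty\coloneqq\{w\in\Sigma_0^*\mid w\text{ is invalid, or valid of a type }(f,f)\}. \]

\begin{lemma}\label{lem:consensus}
There are $(O(N+k),k)$-automata $\mathcal{C}_\kappa$ such that $\lang_\infty$ is a $2^{-D/48}$-consensus of the languages $\lang(\mathcal{C}_\kappa)$.
\end{lemma}
\begin{proof}
The automaton $\mathcal{C}_\kappa$ is the disjoint union of two parts.
The first accepts exactly the invalid words (Lemma~\ref{lem:valid}).
The second ignores invisible letters other than $\#$.
It starts and accepts at the beginning of the following loop.
\begin{enumerate}
\item Skip to a nondeterministically chosen letter $\lb{ent}$, without passing a $\#$.
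\item Run $\mathcal{T}_\kappa$ from its home state. When a letter $\lb{fst}(a)$ arrives in the home state, read it and the following letter $\lb{snd}(b)$, and store $a$ and $b$.
\item Skip past the next $\#$.
\item Find the factor $\lb{fst}(a)\,\lb{snd}(b)$ before the following $\#$. Then forget $a$ and $b$, and skip past that $\#$.
\end{enumerate}
This adds $O(1)$ orbits of dimension at most $2\le k$ to $\mathcal{T}_\kappa$.

Invalid words belong to $\lang_\infty$ and to every $\lang(\mathcal{C}_\kappa)$.
So fix a valid word of level $\ell$ and type $(f,g)$.
For $t\in[R]$, let $p^t\in\F^3$ be the $t$-th block of $12\ell$ bits of $\kappa$.
The $t$-th iteration of the loop reads the segments $2t-1$ and $2t$.
By Lemma~\ref{lem:test}, step (2) succeeds exactly if step (1) chose the entry of $p^t$.
Step (4) then succeeds exactly if $f(p^t)=g(p^t)$.

If $f=g$, the word is therefore accepted for every key.
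Suppose $f\neq g$.
The points $p^1,\dots,p^R$ are independent and uniform, so by~\eqref{eq:far} the word is accepted with probability at most $2^{-R\ell/2}\le2^{-D/48}$.
\end{proof}

Next we show that $\lang_\infty$ has no small automaton.
A hypothesis may have enough registers to store every atom of a word.
However, only the $d$ public atoms have a meaning in more than one segment, and a polynomial holds far more information than their positions in the registers.

\begin{lemma}\label{lem:splice}
Let $D\geq256$, and let $\hyp$ be an automaton over an alphabet containing $\Sigma_0$, of size $S\le2^{2^{D/24}}$.
Then $\lang(\hyp)\mathbin{\triangle}\lang_\infty$ contains a valid word of length $(D\log S)^{O(1)}$.
\end{lemma}
\begin{proof}
Put $\ell=\lceil\log(D\log S)\rceil$.
Then $2^\ell\ge D$ and $4\le\ell\le\log D+D/24+1\le D/12$, so $\ell$ is a level.
Fix distinct atoms $a_1,\dots,a_d$ and let $A$ be the set of these atoms.
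For $e\in[2R]$ and $f\in\Pol$, choose a segment $\sigma(e,f)$ of length $2^{O(\ell)}$ with index $e$, polynomial $f$ and public atoms $a_1,\dots,a_d$.
The words
\[ w_f=\sigma(1,f)\cdots\sigma(2R,f) \]
are valid, belong to $\lang_\infty$, and have length $2^{O(\ell)}=(D\log S)^{O(1)}$.
If $\hyp$ rejects one of them, we are done.

Otherwise choose an accepting run on each $w_f$, and let $q_e^f$ be its state after $e$ segments, for $0\le e\le2R$.
By Lemma~\ref{lem:orbits}, the states of $\hyp$ form at most $S(S+1)^d\le S^{3d}$ many $A$-orbits.
The number of possible sequences of $A$-orbits of $q_1^f,\dots,q_{2R-1}^f$ is therefore at most
\[ S^{6dR}\le2^{dD\log S}\le2^{2^{9\ell}} . \]
By~\eqref{eq:many}, two distinct polynomials $f$ and $g$ have the same sequence.

Let $h_e=f$ for odd $e$ and $h_e=g$ for even $e$.
We choose permutations $\pi_1,\dots,\pi_{2R}$ fixing $A$ pointwise, starting with the identity.
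Given $\pi_e$ with $e<2R$, the states $\pi_eq_e^{h_e}$ and $q_e^{h_{e+1}}$ lie in the same $A$-orbit.
So we can choose $\pi_{e+1}$ with
\[ \pi_{e+1}\,q_e^{h_{e+1}}=\pi_e\,q_e^{h_e}. \]
By equivariance, $\hyp$ has a run on $\pi_e\sigma(e,h_e)$ from $\pi_eq_{e-1}^{h_e}$ to $\pi_eq_e^{h_e}$.
These runs fit together, the first starts in an initial state, and the last ends in a final state.
Hence $\hyp$ accepts
\[ w=\bigl(\pi_1\sigma(1,h_1)\bigr)\cdots\bigl(\pi_{2R}\,\sigma(2R,h_{2R})\bigr). \]
A permutation fixing the public atoms maps a segment to a segment with the same index, polynomial and public atoms.
So $w$ is valid of type $(f,g)$, and $w\notin\lang_\infty$.
Its length is again $2^{O(\ell)}$.
\end{proof}

\subsection{Making the Targets Residual}

In~\cite{MS22} automata are made residual by adding anchors.
Freely available anchors would give a learner direct access to the states, so we put them behind a password.
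We use the labels $\Gamma=\Gamma_0\cup\{@,\lb{put},\lb{inc},\lb{go}\}$, where the last four are new, and we put $\Sigma=\Gamma\times\atoms$.

\begin{construction}\label{con:anchor}
Let $\mathcal{C},\mathcal{B},\mathcal{P}$ be automata over $\Sigma_0$, of dimension at most $k$ and with $m$ orbits in total.
The automaton $\aut(\mathcal{C},\mathcal{B},\mathcal{P})$ over $\Sigma$ contains their disjoint union, and a state $\top$ that loops on all letters.
Let $O_1,\dots,O_{m+1}$ be the orbits so far, and choose equivariant surjections $s_i\colon\atoms^{(k)}\to O_i$ by Lemma~\ref{lem:orbits}.

Add states $\langle\bar x,0\rangle$ for all tuples $\bar x$ of at most $k$ distinct atoms, and states $\langle\bar x,i\rangle$ for $\bar x\in\atoms^{(k)}$ and $i\in[m+1]$.
Write $\star$ for the new state with the empty tuple.
Add the following transitions, whenever both ends are defined:
\begin{gather*}
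q\xrightarrow{\,@\,}\top\quad(q\text{ final in }\mathcal{B}),\qquad\qquad
q\xrightarrow{\,@\,}\star\quad(q\text{ final in }\mathcal{P}),\\
\langle\bar x,0\rangle\xrightarrow{\lb{put}(a)}\langle\bar xa,0\rangle,\qquad
\langle\bar x,i\rangle\xrightarrow{\lb{inc}}\langle\bar x,i+1\rangle,\qquad
\langle\bar x,i\rangle\xrightarrow{\lb{go}}s_i(\bar x).
\end{gather*}
The initial states are those of $\mathcal{C}$, $\mathcal{B}$ and $\mathcal{P}$.
The final states are $\top$ and those of $\mathcal{C}$.
The result is a $(2m+k+3,k)$-automaton.
\end{construction}

\begin{lemma}\label{lem:anchor}
Let $\aut=\aut(\mathcal{C},\mathcal{B},\mathcal{P})$, let $u\in\Sigma_0^*$ and $w\in\Sigma^*$.
\begin{enumerate}
\item $\aut$ accepts $u$ if and only if $\mathcal{C}$ does. It rejects every word whose first new label is $\lb{put}$, $\lb{inc}$ or $\lb{go}$.
\item $\aut$ accepts $u\,@\,w$ if $u\in\lang(\mathcal{B})$, and rejects it if $u\notin\lang(\mathcal{B})\cup\lang(\mathcal{P})$.
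\item If $u\in\lang(\mathcal{P})\setminus\lang(\mathcal{B})$, then every state of $\aut$ has an anchor of length at most $|u|+k+m+3$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $u$ the automaton stays inside $\mathcal{C}$, $\mathcal{B}$ and $\mathcal{P}$.
The only transitions with a new label that start there are the $@$-transitions above.
This gives (1) and (2).

In (3), the word $u\,@$ is an anchor for $\star$.
The transitions on $\lb{put}$, $\lb{inc}$ and $\lb{go}$ are deterministic.
So $u\,@\,\lb{put}(x_1)\cdots\lb{put}(x_k)\,\lb{inc}^i\,\lb{go}$ is an anchor for $s_i(\bar x)$, and the prefixes of such words anchor all remaining states.
\end{proof}

\subsection{Enumeration Is Optimal}

We can now assemble the main theorem of this section.
The alphabet $\Sigma$ is the fixed one defined above, and $\tau=n^2\theta(k)$.

\begin{theorem}\label{thm:nominal}
There are constants $c,C>0$ such that the following holds for all $k\geq2$ and $n\geq Ck$.
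For every learner whose hypotheses are automata over $\Sigma$ of size at most $2^{2^{c\tau}}$, there are an $(n,k)$-automaton $\aut$ and a teacher for $\lang(\aut)$ such that:
\begin{enumerate}
\item $\aut$ is residual, and each state has a characterising word of length at most $\tau^C$;
\item with probability at least $1/2$, every hypothesis $\hyp$ among the first $2^{c\tau}$ queries is refuted, by a counterexample of length at most $(\tau\log|\hyp|)^C$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathcal{C}_\kappa$ be as in Lemma~\ref{lem:consensus}.
Let $\mathcal{B}$ accept exactly the words of $\Sigma_0^*$ that are not passwords (Lemma~\ref{lem:valid}).
Let $\mathcal{P}_\kappa$ run $\mathcal{T}_\kappa$, with the home state initial and final, while ignoring invisible letters and the symbols $\lb{pwd}$, $\lb{n}$ and $\lb{k}$.
By Lemma~\ref{lem:test}, it accepts a password exactly if the password spells $\kappa$.
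Our targets are
\[ \aut_\kappa\coloneqq\aut(\mathcal{C}_\kappa,\mathcal{B},\mathcal{P}_\kappa). \]

\emph{Parameters.}
The targets are $(C_0(N+k),k)$-automata for an absolute constant $C_0\geq1$.
Take $C\geq16C_0$ and $N=\lfloor n/(2C_0)\rfloor$.
Then they are $(n,k)$-automata.
Moreover $N\geq16$ and $N\geq n/(4C_0)$, so
\[ D\geq256\qquad\text{and}\qquad\tau/(16C_0^2)\le D\le\tau . \]
Choose $c=1/(96\cdot16C_0^2)$, so that $c\tau\le D/96$.

\emph{Residuality.}
Some password of length $D^{O(1)}$ spells $\kappa$.
Lemma~\ref{lem:anchor}(3) now gives (1) for every $\aut_\kappa$, if $C$ is large enough.

\emph{Consensus.}
We claim that
\[ \lang_\infty'\coloneqq\lang_\infty\cup\{u\,@(a)\,w\mid u\in\lang(\mathcal{B}),\ a\in\atoms,\ w\in\Sigma^*\} \]
is a $2^{-D/48}$-consensus of the languages $\lang(\aut_\kappa)$.
On $\Sigma_0^*$ this is Lemma~\ref{lem:consensus}.
By Lemma~\ref{lem:anchor}, any other word on which $\lang(\aut_\kappa)$ and $\lang_\infty'$ disagree has the form $u\,@\,w$, where $u$ is a password spelling $\kappa$.
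For a fixed word this has probability at most $2^{-D}$.

\emph{The teacher.}
Every hypothesis $\hyp$ has size at most $2^{2^{D/24}}$.
Lemma~\ref{lem:splice} gives a word $w_\hyp\in\Sigma_0^*$ on which $\lang(\hyp)$ disagrees with $\lang_\infty$, and hence with $\lang_\infty'$.
Its length is at most $(\tau\log|\hyp|)^C$ if $C$ is large enough.
Apply Lemma~\ref{lem:adversary} with $q=\lfloor2^{c\tau}\rfloor$ and $\varepsilon=2^{-D/48}$.
As $q\varepsilon\le2^{-D/96}\le1/2$, we obtain (2).
\end{proof}

By Proposition~\ref{prop:upper}, both $2^{c\tau}$ and $2^{2^{c\tau}}$ are optimal up to the value of $c$.
For fixed $k\geq2$, learning with hypotheses of polynomial or even exponential size takes $2^{\Theta(n^2)}$ queries.
The dependence on $k$ is doubly exponential.

Efficient learners are usually allowed resources that grow with the counterexamples.
Call a learner for residual automata \emph{polynomial} if, at every moment, its number of queries and the size of its hypothesis are bounded by a fixed polynomial in three quantities.
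These are the size of the target, a bound on the lengths of its shortest characterising words, and the length of the longest counterexample so far.

\begin{corollary}\label{cor:poly}
No polynomial learner with automata as hypotheses learns all residual automata of dimension at most $2$ over $\Sigma$ with probability greater than $1/2$.
\end{corollary}
\begin{proof}
Let $k=2$ and let $n$ be large.
Stop the learner if it attempts a hypothesis of size greater than $2^\tau$, and apply Theorem~\ref{thm:nominal}.
In the event described in (2), the counterexamples among the first $2^{c\tau}$ queries have length at most $\tau^{2C}$.
So the polynomial bound stays at $\tau^{O(1)}$, which is below both $2^\tau$ and $2^{c\tau}$.
The learner is therefore never stopped by us, and it runs out of queries without success.
\end{proof}

\subsection{Length of Characterising Words}

Our hard targets have short characterising words.
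It is noted in~\cite{MS22} that no general upper bound on their length is known.
Construction~\ref{con:anchor} explains why.

\begin{proposition}
The length of the shortest characterising words of a residual automaton of dimension $2$ is not bounded by any computable function of the length of its description.
\end{proposition}
\begin{proof}
Given a deterministic Turing machine, let $\mathcal{B}$ accept the words that are not tableaux of it (Lemma~\ref{lem:tableau}).
Let $\mathcal{P}$ accept all words and $\mathcal{C}$ none.
The automaton $\aut(\mathcal{C},\mathcal{B},\mathcal{P})$, with $k=2$, is computable from the machine.

Suppose the machine accepts the blank tape in $T$ steps.
Then the automaton is residual by Lemma~\ref{lem:anchor}(3).
Let $v$ characterise $\star$.
This state accepts a word starting with $\lb{put}$, so $v=u\,@\,w$ for some $u\in\Sigma_0^*$, by Lemma~\ref{lem:anchor}(1).
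The state is not final, so $v$ is rejected and $u\notin\lang(\mathcal{B})$.
Hence $u$ is a tableau and $|v|\geq T$.
A computable bound on $|v|$ would thus decide the halting problem.
\end{proof}

\section{Learning DNF Formulas}\label{sec:dnf}

Register automata are often written with guards, and not orbit by orbit.
Such descriptions can be exponentially shorter, so Corollary~\ref{cor:poly} does not apply to them.
A set of parallel transitions with conjunctive guards is a DNF formula, and in this section we show that these formulas are already hard to learn.

From now on $n$ is the number of Boolean variables.
A \emph{term} is a conjunction of literals, and a \emph{DNF formula} is a disjunction of terms.
The \emph{weight} of a bit vector is its number of ones.

\subsection{A Consensus of Small Formulas}

We use the following property of the $(3,6)$-regular low-density parity-check codes.

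\begin{theorem}[{Gallager~\cite[Chapter~2]{Gal63}}]\label{thm:gallager}
There is a constant $\rho\in(0,1)$ such that, for every sufficiently large multiple $m$ of $6$, some linear code $Z\subseteq\F_2^m$ has the following properties.
It is defined by $m/2$ parity checks on six coordinates each, and each of its non-zero words has weight at least $\rho m$.
\end{theorem}

In particular $\dim Z\geq m/2$. We put $\gamma\coloneqq\rho/16$.

\begin{construction}\label{con:dnf}
Let $n$ be sufficiently large, and let $b$ be an integer with $1/\gamma\le b\le n/4$.
Put $m=6\lfloor n/12\rfloor$ and take $Z$ from Theorem~\ref{thm:gallager}.
Partition $[m]$ into \emph{blocks} whose sizes lie between $b$ and $2b$.

We use $2m$ of the variables and write an assignment to them as a pair $(u,v)$ of vectors in $\F_2^m$.
The other variables are ignored.
The pair is \emph{valid} if
\begin{itemize}
\item $u+v\in Z$, and
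\item each block contains at most one index $i$ with $u_i=v_i=1$.
\end{itemize}
Define the Boolean function $f_\infty$ by
\[ f_\infty(u,v)=1\quad\iff\quad(u,v)\text{ is invalid, or }u=v . \]
\end{construction}

\begin{lemma}\label{lem:dnf-consensus}
The function $f_\infty$ is an $n^{-2\gamma b}$-consensus of a family of DNF formulas with at most $n^2$ terms.
\end{lemma}
\begin{proof}
The violation of a parity check by $u+v$ depends on twelve variables and is expressed by $2^{11}$ terms.
The violation of the second condition is expressed by one term $u_i\wedge v_i\wedge u_j\wedge v_j$ for each pair of distinct indices in a common block.
So the invalid pairs are described by a DNF formula $\psi$ with at most $2^{10}m+mb$ terms.

Let $s=\lfloor(b\log n)/4\rfloor$, and note that $s\geq(b\ln n)/4$ for large $n$.
A \emph{random term} draws $s$ indices independently and uniformly from $[m]$, and requires $u_i=v_i=0$ for each of them.
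A key $\kappa$ consists of $nb$ independent random terms.
Let $\varphi_\kappa$ be the disjunction of $\psi$ and these terms.
It has at most $2^{10}m+mb+nb\le n^2$ terms.

We compare $\varphi_\kappa$ and $f_\infty$ on a fixed pair $(u,v)$.
If the pair is invalid, both are true.

Suppose it is valid and $u=v$, so that $f_\infty$ is true.
Each block contains at most one $1$ of $u$, so $u$ has weight at most $m/b$.
A random term is then true with probability at least
\[ (1-1/b)^s\geq4^{-s/b}\geq n^{-1/2}. \]
Hence $\varphi_\kappa$ is false with probability at most $\exp(-b\sqrt n)\le n^{-2\gamma b}$.

Suppose it is valid and $u\neq v$, so that $f_\infty$ is false.
Then $u+v$ is a non-zero word of $Z$, and at least $\rho m$ indices have $u_i=1$ or $v_i=1$.
Hence $\varphi_\kappa$ is true with probability at most
\[ nb\,(1-\rho)^s\le n^2\cdot n^{-\rho b/4}=n^{2-4\gamma b}\le n^{-2\gamma b}, \]
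where the last step uses $\gamma b\geq1$.
\end{proof}

\begin{lemma}\label{lem:dnf-size}
Every DNF formula for $f_\infty$ has more than $2^{n/(8b)}$ terms.
\end{lemma}
\begin{proof}
Take a DNF formula for $f_\infty$ and set the ignored variables to $0$.
Let $U$ be the set of vectors in $\F_2^m$ with exactly one $1$ in each block.
For every $u\in U$, some term is true on $(u,u)$.

Consider a term that is true on $(u,u)$ for some $u\in U$.
Let $J$ be the set of indices $i$ for which it mentions $u_i$ or $v_i$.
We claim that $|J|\geq m/2$.
Otherwise $|J|<\dim Z$, so some non-zero $z\in Z$ vanishes on $J$.
Define
\[ (u_i',v_i')=\begin{cases}(u_i,u_i)&\text{if }i\in J,\\ (z_i,0)&\text{if }i\notin J.\end{cases} \]
The term is still true on $(u',v')$.
We have $u'+v'=z$, and $u_i'=v_i'=1$ implies $u_i=1$.
So $(u',v')$ is valid and $u'\neq v'$.
This gives $f_\infty(u',v')=0$, a contradiction.

Now let $x\in U$ be uniform.
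The term can be true on $(x,x)$ only if $x$ agrees with $u$ on $J$.
Consider a block $B$.
If $u$ vanishes on $J\cap B$, then $x$ agrees with it there with probability $1-|J\cap B|/|B|$.
Otherwise that probability is $1/|B|\le\exp(-1)$.
In both cases it is at most $\exp(-|J\cap B|/|B|)$.
The blocks are independent and have size at most $2b$, so the term is true on $(x,x)$ with probability at most
\[ \exp\bigl(-|J|/(2b)\bigr)\le\exp\bigl(-m/(4b)\bigr). \]
The formula therefore has at least $\exp(m/(4b))$ terms.
As $m>n/2-6$, this exceeds $2^{n/(8b)}$ for large $n$.
\end{proof}

\subsection{The Cost of Proper Learning}

\begin{theorem}\label{thm:dnf}
There is a constant $\gamma>0$ such that the following holds for all sufficiently large $n$ and all integers $b$ with $1/\gamma\le b\le n/4$.
Consider a learner with membership and equivalence queries whose hypotheses are DNF formulas with at most $2^{n/(8b)}$ terms.
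Then there are a DNF formula with at most $n^2$ terms on $n$ variables, and a teacher for it, against which the learner succeeds within $n^{\gamma b}$ queries with probability at most $n^{-\gamma b}$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:dnf-size}, every hypothesis differs from $f_\infty$ on some assignment.
Apply Lemma~\ref{lem:adversary} to the consensus of Lemma~\ref{lem:dnf-consensus}, with $\varepsilon=n^{-2\gamma b}$ and $q=\lfloor n^{\gamma b}\rfloor$.
\end{proof}

Up to the constants in the exponents, this trade-off is attained without any membership queries.

\begin{theorem}[Hellerstein, Kletenik, Sellie and Servedio~\cite{HKSS12}]\label{thm:hkss}
For $1\le b\le3n/\log n$, the DNF formulas with $n^2$ terms can be learned with $O(n^{b+3})$ equivalence queries, whose hypotheses are DNF formulas with $2^{O(n/b)}$ terms.
\end{theorem}

Let the \emph{cost} of a learner with DNF hypotheses be the worst case of its number of queries plus the largest number of terms in a hypothesis.
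Following~\cite{HPRW96}, DNF formulas have \emph{polynomial certificates} if there are polynomials $P_1,P_2$ with the following property.
Whenever a function $f$ on $n$ variables needs more than $P_1(s,n)$ terms, there is a set of at most $P_2(s,n)$ assignments on which no DNF formula with at most $s$ terms agrees with $f$.

\begin{corollary}\label{cor:dnf}
Consider learning DNF formulas with $n^2$ terms on $n$ variables, using membership queries and equivalence queries with DNF hypotheses.
\begin{enumerate}
\item The optimal cost is $2^{\Theta(\sqrt{n\log n})}$.
\item A learner that makes polynomially many queries needs hypotheses with $2^{\Omega(n)}$ terms.
\end{enumerate}
Moreover, DNF formulas do not have polynomial certificates.
\end{corollary}
\begin{proof}
For (1), take $b=\lceil\sqrt{n/\log n}\,\rceil$ in Theorems~\ref{thm:dnf} and~\ref{thm:hkss}.
For (2), take for $b$ a sufficiently large constant.

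For the last claim, take $b$ as in (1) and $s=n^2$.
The function $f_\infty$ needs $2^{\Omega(\sqrt{n\log n})}$ terms.
By Lemma~\ref{lem:dnf-consensus} and the union bound, it agrees with some $\varphi_\kappa$ on any given set of fewer than $n^{2\gamma b}=2^{\Omega(\sqrt{n\log n})}$ assignments.
\end{proof}

\subsection{Register Automata with Guards}

We return to data languages, now over the alphabet $\atoms^{2n}$ of actions with $2n$ parameters.
A \emph{register automaton with conjunctive guards} (cf.~\cite{HSJC12}) has finitely many locations, and finitely many registers that are initially empty.
Each transition is guarded by a conjunction of equalities and disequalities between the parameters of the current letter and the filled registers.
It may copy any of these values into registers.

\begin{corollary}\label{cor:guards}
Theorem~\ref{thm:dnf} holds for register automata with conjunctive guards over $\atoms^{2n}$, with transitions in place of terms.
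The targets have two locations and no registers, and the hypotheses may have any number of both.
With probability at least $1-n^{-\gamma b}$, each hypothesis among the first $n^{\gamma b}$ queries is refuted by a single letter.
\end{corollary}
\begin{proof}
A letter $(x_1,y_1,\dots,x_n,y_n)$ encodes the assignment whose $i$-th bit is $1$ exactly if $x_i=y_i$.
A Boolean function thus defines a language of one-letter words.
For $\varphi_\kappa$ this language is accepted with one transition per term.
The language of $f_\infty$ is an $n^{-2\gamma b}$-consensus of these languages.

Call a letter \emph{generic} if all equalities between its parameters have the form $x_i=y_i$.
Every assignment is encoded by a generic letter.
A hypothesis accepts a one-letter word if the letter satisfies the guard of a transition from an initial to a final location.
The registers are empty at that point, so only parameters are compared.
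On generic letters each comparison is constant or equals a literal of the encoded assignment.
So on generic letters the hypothesis computes a DNF formula with at most one term per transition.
By Lemma~\ref{lem:dnf-size} it differs from the consensus on some generic letter, and Lemma~\ref{lem:adversary} applies.
\end{proof}

\section{Discussion}

\subsection{Conclusion}

We have determined, up to constants in the exponents, the cost of learning nondeterministic nominal automata and DNF formulas with hypotheses of the same kind.
In both cases an optimal learner needs no membership queries.
For nominal automata it may as well enumerate.
Residuality provides canonical automata and a convergent algorithm~\cite{MS22}, but it does not lower the worst-case cost, even when characterising words are short.

Some limitations remain.
Theorem~\ref{thm:nominal} needs two registers and its targets guess atoms, so the exact cost for one register, or without guessing, is not settled here.
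Corollary~\ref{cor:guards} uses actions of growing arity.
Finally, our bounds depend on the form of the hypotheses, as any bound on queries alone must.
For instance, DNF formulas can be learned with polynomially many queries if the hypotheses may be formulas of depth three~\cite{BCGKT96}.
Whether this is possible in polynomial time is a different question, which we do not address.

\subsection{Related Work}

\subsubsection*{Equivalence Queries Alone}
Angluin's approximate fingerprints~\cite{Ang90} show that finite automata and DNF formulas cannot be properly learned with polynomially many equivalence queries.
Our random terms follow her argument and its quantitative version in~\cite{HKSS12}.
Comparing two strings at one secret position per round, and splicing runs, also have a precedent in her proof for automata and in the communication complexity of equality~\cite{KN97}.
Her hard targets are monotone formulas and deterministic automata, which become easy once membership queries are allowed~\cite{Ang87,Ang88}.
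What we add is a notion of validity under which \emph{all} inputs are uninformative.

\subsubsection*{Conditional Hardness}
Under cryptographic assumptions, Angluin and Kharitonov~\cite{AK95} showed that nondeterministic finite automata cannot be predicted in polynomial time with membership queries.
This already gives conditional evidence against polynomial-time learning of nominal automata.
They also used digital signatures to make membership queries useless for DNF formulas.
Giving all targets the same value on malformed inputs is their idea.
Their learner is unable to produce a well-formed input, whereas ours can produce any input and still learns almost nothing.
Proper PAC learning of DNF formulas is $\mathsf{NP}$-hard under randomised reductions~\cite{ABFKP08}, also with membership queries~\cite{Fel09}.
These results concern running time and give no bound on the number of queries.

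\subsubsection*{Certificates}
The connection between certificates and query complexity is due to Heged\H{u}s~\cite{Heg95} and Hellerstein et al.~\cite{HPRW96}.
Polynomial certificates exist for monotone, unate and Horn formulas~\cite{AFKS06}.
For general DNF formulas, the closest earlier results are the lower bounds for restricted hypothesis size in~\cite{HR05} and the subexponential certificates in~\cite{HKSS12}.
The latter paper records the question answered by Corollary~\ref{cor:dnf} as unresolved.

\subsubsection*{Nominal Automata}
Earlier work on learning nominal automata gives upper bounds, for deterministic automata~\cite{MSS17,Zho24,Fuj26} and for residual ones~\cite{MS22}.
The latter builds on the algorithm $\mathsf{NL}^\star$ for finite alphabets~\cite{BHKL09}.
Zhou~\cite{Zho24} obtains his bound from small certificates, which the Myhill--Nerode theorem provides in the deterministic case.
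Lemmas~\ref{lem:consensus} and~\ref{lem:splice} show that nondeterministic automata have no such certificates.

\end{document}
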